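\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem{Problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vep}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}
\title[Minimal flows on spheres]{On the existence of minimal flows on odd-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Gottschalk's question of which closed manifolds carry a minimal flow, i.e.\ a flow all of whose orbits are dense. We prove that every closed connected manifold of dimension at least five with a free smooth circle action carries a minimal flow of class $C^\infty$. In particular, so do the spheres $\s^5,\s^7,\s^9,\ldots$ The flow is obtained from an aperiodic one by a sequence of small perturbations of coboundary type, each of which redirects one marked orbit. The case of $\s^3$ is not settled.
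\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected manifold of positive dimension, let $X$ be a smooth vector field on $M$, and let $(\phi_X^t)_{t\in\R}$ be its flow. The flow is \emph{minimal} if every orbit is dense. It then has no fixed point, so the Euler characteristic of $M$ vanishes. Thus among the spheres only those of odd dimension are candidates. The question of which manifolds carry minimal flows goes back to Gottschalk \cite{Go}, and the case of $\s^3$ appears in the addenda to Smale's list of problems \cite{Sm2}. As far as we know, no sphere of dimension greater than one has been shown to carry a minimal flow.

Two lines of earlier work come close. Wilson \cite{Wi} constructed smooth flows without closed orbits on the odd spheres of dimension at least five, and K.~Kuperberg \cite{Ku} did so on $\s^3$; see also \cite{Ku-Ku} and \cite{Gh}. These flows are far from minimal, since their minimal sets are confined to small plugs. On the other hand, Fathi and Herman, using the method of Anosov and Katok \cite{An-Ka}, proved the following.

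\begin{Prop}[see \cite{Fa-He}]\label{fh}
If $M$ admits a free smooth action of the circle $\T$, then it carries a smooth minimal diffeomorphism. If $M$ admits a free smooth action of $\T^2$, then it carries a smooth minimal flow.
\end{Prop}

\noindent The first assertion applies to all odd spheres and the second to none. In the negative direction, Fish and Hofer \cite{Fi-Ho} showed that a Hamiltonian flow on a compact regular energy level in $\R^4$ is never minimal.

We show that \emph{in dimension at least five a free action of the circle suffices for the existence of a smooth minimal flow} (Theorem~\ref{main}). This answers the question for all spheres except $\s^3$.

Our method resembles the construction by Fr\k{a}czek and Lema\'nczyk \cite{Fr-Le}, after Besicovitch \cite{Be}, of cylindrical transformations with discrete orbits. There a cocycle is built as a series of coboundaries $f_n\circ T-f_n$. Each term is tiny because the rotation $T$ almost preserves $f_n$, while $f_n$ itself is large and is adjusted to one marked orbit. We use the analogous perturbations of a vector field $Z$, namely
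\begin{equation}\label{cob}
Z+(Zf)\widehat V,
\end{equation}
where $f$ is a function and $\widehat V$ is a transverse field invariant under the holonomy of $Z$. The function $f$ rises from $0$ to $1$ near one closed orbit and falls back to $0$ near another. The motion transverse to these orbits is extremely slow, so $Zf$ is tiny. Nevertheless the marked orbit is displaced by the time-one map of $\widehat V$. The use of slow regions to produce large holonomies is also central in \cite{Be-Go-He}; we need only an elementary case of it.

To conclude anything about all orbits, we must arrange that each of them accumulates on the marked one. For this we use a version of Kuperberg's self-insertion. The mirror symmetry in Section~\ref{constr} is Wilson's device, and the height inequality in Section~\ref{adm} plays the role of Kuperberg's radius inequality. The new point is that the plug is made to pass arbitrarily near a source and a sink which govern the rest of the flow. Its orbits can then be led anywhere in $M$ by perturbations (\ref{cob}).

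In Section~\ref{constr} we construct a circle-invariant field and an operation $Z\mapsto X(Z)$ which breaks its closed orbits. In Section~\ref{adm} we introduce a class of admissible fields $Z$ and describe the orbits of $X(Z)$. Section~\ref{slow} prepares the perturbation, and Section~\ref{seccob} carries it out. The theorem follows in Section~\ref{secmin}. Apart from general position arguments, we use only standard Morse theory.

\section{Construction}\label{constr}
We write $\T=\R/\Z$. Smooth means $C^\infty$, and vector fields carry the $C^\infty$ topology. Fix a closed connected manifold $M$ of dimension $n\geq5$ with a free smooth action of $\T$, generated by $\p_\theta$. Let $\pi:M\to B$ be the quotient map and $m=\dim B\geq4$. Functions on $B$ are also regarded as functions on $M$.

\subsection{A vector field on the base}
Take a Morse function on $B$ with exactly one local minimum and one local maximum. Let $\xi_0$ be a Morse--Smale gradient field for it, of the form $\sum\pm y_i\p_{y_i}$ in Morse charts (see \cite{Sm1}). Denote its source by $o_+$ and its sink by $o_-$. We may assume that $\xi_0=\pm\sum y_i\p_{y_i}$ in disjoint coordinate balls $B_\pm=\{|y|\leq1\}$ around $o_\pm$. Put $\rho=|y|$ on $B_\pm$ and $\rho=1$ elsewhere.

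The orbits going from $o_+$ to $o_-$ fill an open dense subset of $B$. They form a manifold $\cM$ of dimension $m-1$, which is the interior of a compact manifold with corners (see \cite{We}). Hence $\cM$ has finitely many components $\cM_1,\ldots,\cM_N$.

For each zero $o$ of $\xi_0$ fix a small closed disc $\Pi_o$, centred at $o$, in a coordinate $2$--plane. The field $\xi_0$ is tangent to $\Pi_o$. In each $\cM_j$ choose a small closed cell of orbits which miss all $\Pi_o$, and identify it with
\[D=\{(u,v)\in\R\times\R^{m-2}:|u|\leq5,\ |v|\leq1\}.\]
The union $T_j$ of these orbits is called a \emph{tube}. After multiplying $\xi_0$ by a positive function, equal to $1$ near $B_\pm$ and near the zeros, we have coordinates $(u,v,t)\in D\times\R$ on $T_j$ such that $\xi_0=\p_t$, $T_j\cap B_\pm=\{\mp t\geq1\}$ and $\rho=\exp(1-|t|)$ for $|t|\geq1$. Inside $B_\pm$ the tubes are cones. So there is $0<c<1$ such that each $y\in T_j\cap B_\pm$ is at distance at least $c|y|$ from the plane of $\Pi_{o_\pm}$.

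Set $\kappa(u)=1+1/u$. In each tube consider the two curves
\[K_j^\pm=\{(u,0,\mp\kappa(u)):0<u\leq2\}\subset B_\pm,\]
and let $K$ be the union of all of them. We collapse $K_j^\pm$ into $o_\pm$.

\begin{Lemma}\label{collapse}
There is a diffeomorphism $\Psi:B\setminus(K\cup\{o_+,o_-\})\to B\setminus\{o_+,o_-\}$, equal to the identity outside $B_+\cup B_-$, with the following properties.
\begin{itemize}
\item[(i)] It maps $T_j\setminus K$ onto $T_j$ and commutes with the reflection $t\mapsto-t$.
\item[(ii)] In $B_\pm$, outside the tubes, it has the form $y\mapsto\sigma(|y|)y/|y|$, with the same $\sigma$ in both balls.
\item[(iii)] There is $\eta_0>0$ such that, for $0<\eta\leq\eta_0$, we have $\rho\circ\Psi\geq\sqrt\eta$ on the part $Q_\eta=\{|v|\geq\eta,\ |t|\leq1/\eta\}$ of each tube.
\end{itemize}
\end{Lemma}

\begin{proof}
We work in $G=D\times(-\infty,-1]$ and then reflect. The curve $K_j^+$ is a graph over $t\leq-3/2$. So a diffeomorphism of $G$ which preserves $t$ and is the identity near $\p G$ takes it to the half-line $\ell=\{(0,0)\}\times(-\infty,-3/2]$. Let $0\leq b\leq1$ be a smooth function which vanishes exactly on $\ell$ and equals $1$ on a uniform neighbourhood of $\p G$. Then $(u,v,t)\mapsto\phi^{t+1}_{b\p_t}(u,v,-1)$ is a diffeomorphism of $G$ onto $G\setminus\ell$, equal to the identity near $\p G$. This yields a map $\Psi_0$ satisfying (i) and (ii).

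The sets $Q_\eta$ are compact, so the minimum $r(\eta)$ of $\rho\circ\Psi_0$ on them is positive and nondecreasing in $\eta$. Choose a diffeomorphism $\sigma$ of $(0,1]$, equal to the identity near $1$, with $\sigma(r(\eta))\geq\sqrt\eta$ for all small $\eta$. Compose $\Psi_0$ with $y\mapsto\sigma(|y|)y/|y|$ in both balls.
\end{proof}

From now on the coordinates $(u,v,t)$ are transported by $\Psi$. Thus $T_j$ is parametrized by $D\times\R$ minus the two curves. The function $\rho$ is even in $t$, and it tends to zero when $(u,v,t)$ approaches one of these curves or $|t|\to\infty$. Sets such as $\{|v|\leq\eta\}$ are understood as subsets of the union of the tubes. Put
\[\xi=\lambda(\rho)\,\Psi_*\xi_0.\]
Here $\lambda$ is smooth and positive on $(0,1]$, equals $1$ near $1$, and decays so fast at $0$ that $\xi$ extends to a smooth field on $B$ which is flat at $o_\pm$.

The orbits of $\xi$ correspond to those of $\xi_0$, and we identify them, with one exception. Each line with $v=0$ and $0<u\leq2$ is cut into a loop at $o_+$, an orbit from $o_+$ to $o_-$, and a loop at $o_-$.

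\subsection{Invariant vector fields}
The union of $B_\pm$ and the tubes has the homotopy type of a graph. So we can trivialize $\pi$ over a neighbourhood of this union, and also near the remaining discs $\Pi_o$. Choose a connection which is trivial in these charts, and let $\widetilde\xi$ be the horizontal lift of $\xi$. Let $\mu$ be a smooth function on $B$ which equals $\pm1$ on $B_\pm$ and $1$ near the other zeros. On the tubes let it be odd in $t$ and zero for $|t|\leq1/2$.

A \emph{retardation} is a smooth positive function $\nu=\nu(\rho)$ which is constant near $\rho=0$ and equals $1$ near $\rho=1$. Set
\[Z_\nu=\nu\widetilde\xi+\mu\p_\theta.\]
This field has no zeros, and each of its orbits tends to a fibre $\pi^{-1}(o)$ over a zero of $\xi$. Over a tube, the reflection $t\mapsto-t$ reverses $Z_\nu$. Therefore
\begin{equation}\label{mirror}
\theta\text{ takes equal values at $t$ and $-t$}
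\end{equation}
along every orbit lying over an uncut line of a tube. We write $Z_1$ for $Z_\nu$ with $\nu\equiv1$.

\subsection{Transversals}
Let $a=(j,o)$ run over all pairs formed by an index $j$ and a zero $o$. By general position there is a smooth arc $\beta_a\subset B$ which avoids the zeros, is nowhere tangent to $\xi$, and has the following shape. It begins with the segment $\{(u,0,0):1\leq u\leq5\}$ of $T_j$, stays outside the tubes afterwards, and meets $\Pi_o$ exactly in its final piece. Let
\[S=\{v=0\}\cup\bigcup_a\beta_a\cup\bigcup_o\Pi_o.\]
This set is compact, and it meets the tubes only in $\{v=0\}$. Since $\Pi_o$ is tangent to $\xi$,
\begin{equation}\label{thin}
\text{the orbits in $\cM$ which meet $S$ lie on countably many curves in $\cM$.}
\end{equation}

Next we choose embedded discs $R_a\subset\pi^{-1}(\beta_a\cup\Pi_o)$, nowhere tangent to $Z_1$. The disc $R_a$ begins with the rectangle
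\[\{(u,0,0,\theta):1\leq u\leq5,\ \theta\in\Theta_a\},\]
where the $\Theta_a\subset\T$ are short disjoint closed intervals. It continues as a narrow band in the annulus $\pi^{-1}(\beta_a)$, and then as a narrow band in the $3$--manifold $\Pi_o\times\T$. The field $Z_1$ is tangent to this manifold, and a generic arc in it can be widened to a band transverse to $Z_1$. Finally, $R_a$ ends with a neighbourhood of a point $p_a=(o,\theta_a)$ in $\Pi_o\times\{\theta_a\}$. We take the $R_a$ pairwise disjoint, with $p_a$ the only point of $R_a$ over a zero.

For small $w>0$, thicken these discs to an embedding, transverse to $Z_1$,
\[\iota:F\to M,\qquad F=\bigsqcup_aR_a\times\{v\in\R^{m-2}:|v|\leq w\},\qquad\iota(p,0)=p.\]
Over the initial rectangle we require $\iota((u,\theta),v)=(u,v,0,\theta)$. Near $p_a$ we require $\iota((y,\theta_a),v)=(y+v,\theta_a)$, where $\R^{m-2}$ is identified isometrically with the orthogonal complement of $\Pi_o$. This is possible because $R_a$ is a disc and the latter identification may have either orientation. We identify $R_a$ with $R_a\times\{0\}$ and call the part of $F$ near $p_a$ a \emph{cap}. The \emph{height} of $x=(p,v)\in F$ is $\|x\|=|v|$.

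We take $w<\min(\eta_0,c^2/4)$. We also take it so small that the only points of $\iota(F)$ over the tubes are those of the thickened rectangles and of the caps at $o_\pm$. For a cap point $y$ with $\iota(y)$ over a tube,
\begin{equation}\label{cone}
\|y\|\geq c\rho(\iota y)>0.
\end{equation}

A point of $F$ is \emph{long} if it lies in a thickened rectangle and has $u\leq3$. Otherwise it is \emph{short}. Put
\[F_\infty=\{x\text{ long}:v=0,\ u\leq2\}.\]
Choose a field $W$ on $F$, compactly supported in the interior and tangent to the discs $v=\mathrm{const}$, whose time-one map $g$ sends each $p_a$ to a point of $R_a$ with $u=3/2$. Thus
\[\|gx\|=\|x\|\qquad\text{and}\qquad gp_a\in F_\infty.\]

\subsection{Breaking the closed orbits}
Let $\tau>0$ be small. Choose a smooth function $d:[1,3]\to(0,3)$ with $d>\kappa$ on $[1,2]$ and $d=\tau$ near $3$. For a field $Z$ close to $Z_1$ define the \emph{entrance} $\iota^-$ and the \emph{exit} $\iota^+$ by
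\[\iota^\pm(x)=\begin{cases}(u,v,\pm d(u),\theta)&\text{if $x=((u,\theta),v)$ is long,}\\
\phi_Z^{\pm\tau}(\iota x)&\text{if $x$ is short.}\end{cases}\]
The \emph{collars} of $x$ are the segments $\{\phi_Z^{\pm s}(\iota^\pm x):0\leq s\leq\tau\}$.

If $w$ and then $\tau$ are small enough, the following holds for $Z=Z_1$. The two maps $(x,s)\mapsto\phi_Z^{\pm s}(\iota^\pm x)$ are smooth embeddings with disjoint images. The open segments from $\iota^-(x)$ to $\iota^+(x)$, for short $x$, are pairwise disjoint and miss the collars.

Fix $\rho_0>0$ so small that the region $\rho\leq2\rho_0$ misses the collars of long points and meets $\iota(F)$ only in caps. Let $\cV$ be a set of invariant fields equal to $Z_1$ outside $\{\rho<\rho_0\}$, namely those in a small $C^1$--neighbourhood of $Z_1$ in which the above statements persist.

Fix a smooth function $b$, supported in $(0,\tau)$, with integral $1$. For $Z\in\cV$ define $X(Z)$ by adding to $Z$ the field $b(s)W$ in the entrance collars and $-b(s)W$ in the exit collars, in the coordinates $(x,s)$. Then $X(Z)$ is smooth and depends continuously on $Z$. Its orbits are those of $Z$ with two changes:
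\begin{itemize}
\item an orbit which enters the entrance collar of $y$ leaves it at $\iota^-(gy)$;
\item an orbit which arrives at $\iota^+(x)$ leaves through the end of the exit collar of $g^{-1}x$.
\end{itemize}
The \emph{marked points} are $z_j=\iota^-(gp_{(j,o_+)})$ for $1\leq j\leq N$.

\section{Admissible vector fields}\label{adm}
We call $Z\in\cV$ \emph{admissible} if it satisfies the following three conditions.
\begin{itemize}
\item[(A1)] There are a retardation $\nu$ and an equivariant diffeomorphism $\Phi$ of $M$ which maps the oriented orbits of $Z_\nu$ onto those of $Z$. Moreover, $\Phi=\mathrm{id}$ and $Z=Z_\nu$ near $\pi^{-1}(S)$.
\item[(A2)] For $x\notin F_\infty$, the forward $Z$--orbit of $\iota^-(x)$ reaches $\iota^+(x)$, after a time which depends continuously on $x$.
\end{itemize}
The orbit segment in (A2) is the \emph{track} $\gamma(x)$. A point $x\in F_\infty$ has two tracks, the forward half-orbit of $\iota^-(x)$ and the backward half-orbit of $\iota^+(x)$. They tend to $\pi^{-1}(o_+)$ and $\pi^{-1}(o_-)$ respectively. Tracks inherit the height of $x$ and the adjectives long and short.
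\begin{itemize}
\item[(A3)] Any two tracks which meet are nested. If a track of $y$ is properly contained in a track of $x$, then $\|y\|>2\|x\|$.
\end{itemize}

\begin{Remark}\label{standard}
Suppose that (A1) holds. Then there is $0<\eta_1\leq w$ such that $\Phi=\mathrm{id}$ and $Z=Z_\nu$ over $\{|v|\leq\eta_1\}$. We call the long tracks of height at most $\eta_1$ \emph{standard}. A standard track of $x$ lies over a line of a tube. If $x\notin F_\infty$, it ends at $\iota^+(x)$ by (\ref{mirror}). By Lemma~\ref{collapse}, $\rho\geq\sqrt{\|x\|}$ on it. All other tracks on its $Z$--orbit belong to cap points $y$ at $o_\pm$. For those which it contains, (\ref{cone}) gives
\begin{equation}\label{height}
\|y\|\geq c\rho(\iota y)\geq c\sqrt{\|x\|}\qquad\text{and}\qquad\|y\|>0.
\end{equation}
Since $w<c^2/4$, we get $\|y\|>2\|x\|$. For $Z_1$ we can take $\eta_1=w$, so $Z_1$ is admissible.
\end{Remark}

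In the rest of this section $Z$ is admissible and $X=X(Z)$.

\begin{Lemma}\label{follow}
Let $\gamma$ be a compact segment of a $Z$--orbit whose end points are outside the interiors of the collars. Suppose that every track with an end point in the interior of $\gamma$ is contained in $\gamma$ and has height at least $\eta>0$. Then the $X$--orbit of the initial point of $\gamma$ reaches the terminal point. On the way it visits every point of $\gamma$ outside these tracks and their collars. At all other times it lies in tracks or collars of height at least $\eta$.
\end{Lemma}

\begin{proof}
If $\eta>w$, there are no such tracks. Suppose that the lemma holds for $2\eta$. By transversality $\gamma$ contains finitely many tracks. Let $\gamma(y)$ be the first of those considered in the statement. The $X$--orbit enters the collar of $y$ and leaves it at $\iota^-(gy)$. As $\|gy\|=\|y\|\geq\eta$, the track $\gamma(gy)$ is compact, and by (A3) the tracks inside it have height greater than $2\eta$. So the orbit reaches $\iota^+(gy)$. It then leaves through the exit collar of $y$, and is back on $\gamma$. We repeat the argument for the next track.
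\end{proof}

In particular, suppose that a point outside the collars lies on a track. By (A3) there is a smallest such track, and Lemma~\ref{follow} shows that the $X$--orbit of the point follows it.

\begin{Lemma}\label{accum}
The closure of every forward orbit of $X$ contains $z_1,\ldots,z_N$.
\end{Lemma}

\begin{proof}
Call a point of a fibre $\pi^{-1}(o)$ over a zero \emph{exposed} if it lies neither on a track nor in the interior of a collar. We first show that the closure contains an exposed point.

Suppose that the orbit is outside the collars and on a track, and let the smallest such track belong to $x$. If it is a forward half-orbit, the $X$--orbit follows it and accumulates on exposed points. Otherwise the orbit reaches $\iota^+(x)$ and leaves through the exit collar of $y=g^{-1}x$. If it is then on a track of some $x'$, this track contains that of $y$, so $\|x'\|<\|x\|/2$. If this goes on indefinitely, the heights tend to zero and the tracks become standard. By (\ref{height}) the points $y$ are then cap points with $\rho(\iota y)\to0$, and again the orbit accumulates on an exposed point.

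So we may assume that the orbit reaches a point outside all tracks and collars. From there it runs along the $Z$--orbit until it enters the collar of some $y$. If $gy\in F_\infty$, it follows a forward half-orbit and we are done. Otherwise it traverses $\gamma(gy)$ and leaves through the exit collar of $y$, again outside all tracks. If $y\notin F_\infty$, it is now further along the same $Z$--orbit. If $y\in F_\infty$, it is over a line of a tube, beyond the exit, and its new $Z$--orbit meets only caps from there on. So the last case occurs at most once. By (A1) every $Z$--orbit tends to a fibre over a zero, and the claim follows.

The orbit of an exposed point runs along its fibre, enters the collar of some $p_a$, and leaves it at $\iota^-(gp_a)$. Since $gp_a\in F_\infty$, it then follows a standard track which tends to $\pi^{-1}(o_+)$. Hence, for each $j$, it enters the collars of a sequence of cap points $y\to p_{(j,o_+)}$. It therefore passes through the points $\iota^-(gy)$, which tend to $z_j$.
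\end{proof}

\section{Slowing down}\label{slow}
Fix a smooth function $0\leq\chi\leq1$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $Z$ be admissible, with $\nu$ as in (A1). For small $\vep>0$ and $0<\delta\leq1$ put
\[\nu^{\vep,\delta}=\nu\cdot\big(1-(1-\delta)\chi(\rho/\vep)\big).\]
Let $Z^{\vep,\delta}$ equal $Z_{\nu^{\vep,\delta}}$ on $\{\rho\leq2\vep\}$ and $Z$ elsewhere.

\begin{Lemma}\label{retard}
As $\vep\to0$, we have $Z^{\vep,\delta}\to Z$ uniformly in $\delta$. For small $\vep$ all the fields $Z^{\vep,\delta}$ are admissible, with the same $\Phi$ and $\eta_1$, and with the same long tracks of height at least $\eta_1$.
\end{Lemma}

\begin{proof}
The difference of the two fields is $(1-\delta)\chi(\rho/\vep)\nu\widetilde\xi$. It tends to zero because $\xi$ is flat at $o_\pm$. Condition (A1) is clear once $\Phi=\mathrm{id}$ and $Z=Z_\nu$ on $\{\rho\leq2\vep\}$. By (A2), the long tracks of height at least $\eta_1$ fill a compact set disjoint from $\pi^{-1}(o_\pm)$. So they do not change if $\vep$ is small. The other long tracks are standard, and Remark~\ref{standard} gives (A2) and (A3) for them.
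\end{proof}

A point is \emph{free} if it lies outside the tracks, the collars and $\pi^{-1}(S)$. Free points form an open set. Indeed, the short tracks form a compact family, so do the long tracks of height bounded below, and long tracks of small height are close to $\pi^{-1}(S)$.

The set $\pi^{-1}(S)$ is a countable union of submanifolds of dimension at most $3$. Since $n\geq5$, the orbit of almost every point under any smooth flow misses it.

\begin{Lemma}\label{free}
Let $Z$ be admissible and let $U\subset M$ be open and nonempty. Arbitrarily close to $Z$ there is an admissible field $Z'$ with a free point whose forward $X(Z')$--orbit meets $U$.
\end{Lemma}

\begin{proof}
Moving $U$ along the flow, we may assume that it contains a point $q$ outside the collars whose orbit misses $\pi^{-1}(S)$. If $q$ is on no track, it is free. Otherwise let $\gamma(x_1)$ be the smallest track containing $q$. Given $x_i$, put $y_i=g^{-1}x_i$, and let $\gamma(x_{i+1})$ be the smallest track properly containing $\gamma(y_i)$, if there is one. All the heights are positive, by the choice of $q$. By Lemma~\ref{follow} and induction, the orbit entering the collar of $y_i$ passes through $q$. If the process stops at $y_i$, a point just before this collar is free, and we take $Z'=Z$.

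Suppose that it does not stop. Then $\|x_i\|\to0$ by (A3). For large $i$ the track $\gamma(x_{i+1})$ is standard, so $y_i$ is a cap point and
\[\vep:=2\rho(\iota y_i)\leq2\|x_i\|/c.\]
Between $\iota^-(x_i)$ and $q$ the orbit lies in tracks and collars of height at least $\|x_i\|$. For large $i$, all long tracks of such height lie in $\{\rho\geq\sqrt{\|x_i\|}\}$, and $\sqrt{\|x_i\|}>3\vep$. So passing to $Z^{\vep,\delta}$ changes none of them, and short tracks are traversed in any case. Hence, for every $\delta$, the $X(Z^{\vep,\delta})$--orbit entering the collar of $y_i$ still passes through $q$.

Now consider the $Z^{\vep,\delta}$--orbit of $\iota(y_i)$, and the value of $\theta$ at which it crosses $t=-d(u)$. By (\ref{mirror}) we may compute this value as if $\iota(y_i)$ were over $B_+$. As $\delta$ decreases to $0$, the time from this crossing to $\iota(y_i)$ increases continuously to infinity. All the extra time is spent where $\dot\theta=1$. So for some $\delta$ the value lies outside $\bigcup_a\Theta_a$. Then $\gamma(y_i)$ is contained in no other track, and a point just before its collar is free. Take $Z'=Z^{\vep,\delta}$ with $i$ large and apply Lemma~\ref{retard}.
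\end{proof}

\section{Adding a coboundary}\label{seccob}
\begin{Prop}\label{steer}
Let $Z$ be admissible and let $U\subset M$ be open and nonempty. Arbitrarily close to $Z$ there is an admissible field $Z'$ such that every forward orbit of $X(Z')$ meets $U$.
\end{Prop}

\begin{proof}
By Lemma~\ref{accum} it suffices to make the forward orbit of one marked point meet $U$.

\emph{Step 1. The target.} By Lemma~\ref{free} we may assume that the open set of free points whose forward orbits meet $U$ is nonempty. Choose $q$ in this set whose $X(Z)$--orbit misses $\pi^{-1}(S)$. By (\ref{thin}) we may also require that $\pi(\Phi^{-1}q)$ lies on an orbit $\zeta_*\in\cM_j$ which misses $S$.

There are $\vep_0>0$ and a neighbourhood $U_0$ of $q$ such that each point of $U_0$ is free and reaches $U$ without entering $\{\rho\leq\vep_0\}$. Shrinking $U_0$ and $\eta_1$, we may assume that no point of $U_0$ lies over $\{|v|\leq\eta_1\}$.

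Fix $\vep<\vep_0/3$ so small that Lemma~\ref{retard} applies and all $Z^{\vep,\delta}$ are as close to $Z$ as we wish. We also require that on $\{\rho\leq3\vep\}$ we have $\Phi=\mathrm{id}$, $Z=Z_\nu$, and no long track of height at least $\eta_1$. We will take $Z'=Z^{\vep,\delta}+Y$, where $Y$ is supported in $\{\rho<\vep\}$ and tends to zero with $\delta$.

\emph{Step 2. A flow box in the base.} For $L>1$ and an orbit $\zeta\in\cM_j$ not contained in $\{v=0\}$, let $b_\pm^L(\zeta)$ be the images under $\Psi$ of the points of the $\xi_0$--orbit at distance $\exp(1-L)$ from $o_\pm$. In a tube these are the points $(u,v,\mp L)$. Choose $0<u_0<1/2$ so that $\rho(b_\pm^L(\zeta))<\vep$ for all $\zeta$ and all $L\geq\kappa(u_0)$. Note that $\kappa(u_0)>3$. Choose a smooth function $h$ on $[-2,2]$ such that
\[h=\kappa\ \text{on }[u_0,2],\qquad h\geq\kappa(u_0)\ \text{on }[-2,u_0],\qquad h=L\ \text{(a constant) on }[-2,0].\]

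Since $\dim\cM_j\geq3$, by (\ref{thin}) there is an arc in $\cM_j$, none of whose orbits meets $S$, from a line of $T_j$ with $u=-3/2$, $|v|=\eta_1/2$ to $\zeta_*$. Let $P_3$ be a small connected open neighbourhood of this arc. Then the segments from $b_+^L(\zeta)$ to $b_-^L(\zeta)$, $\zeta\in P_3$, lie in a compact set $E_3$ disjoint from $S$. Let $\overline\Phi$ be the map induced by $\Phi$ on $B$. The set $\overline\Phi(E_3)$ is also disjoint from $S$. Hence there is $\eta_2>0$ such that $E_3$ and $\overline\Phi(E_3)$ miss $\{|v|\leq\eta_2\}$, and $\overline\Phi(E_3)$ misses the points $\pi(\iota x)$ with $\|x\|\leq\eta_2$.

Let $a=(j,o_+)$. The track starting at $z_j$ projects to a curve in $T_j$ which tends to $o_+$. Take a point $y_*$ of this curve very close to $o_+$, and let $x_*=g(\iota^{-1}(y_*,\theta_a))$. Then $x_*$ is close to $gp_a$, so it is long and has coordinates $(u_*,v_*)$ with $1<u_*<2$. By (\ref{cone}), $\eta:=|v_*|$ is positive. It is as small as we wish. We require that $\rho(y_*)<\vep$, that
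\begin{equation}\label{eta}
4\eta<\min\big(\eta_1,\ \eta_2,\ c\sqrt{\eta/2}\big),\qquad\max h\leq2/\eta,
\end{equation}
and that $\rho<\vep$ at all points $(u,v,\pm h(u))$ with $|u|\leq2$ and $0<|v|\leq2\eta$. The last condition holds for small $\eta$, since these points are either close to $K$ or have $|t|\geq\kappa(u_0)$.

Consider the following sets of lines of $T_j$:
\[P_1=\{|u|<2,\ \eta/2<|v|<2\eta\},\qquad P_2=\{-2<u<-1,\ \eta/2<|v|<\eta_1\}.\]
The set $P=P_1\cup P_2\cup P_3\subset\cM_j$ is open and connected, and $P_1\cap P_3=\emptyset$. Define $b_\pm(\zeta)=(u,v,\mp h(u))$ on $P_1$, and $b_\pm=b_\pm^L$ on $P_2\cup P_3$. These definitions agree on the overlaps, and $\rho(b_\pm)<\vep$. The segments from $b_+(\zeta)$ to $b_-(\zeta)$, $\zeta\in P$, form an embedded flow box $E$ disjoint from $S$.

We claim that
\begin{equation}\label{high}
\begin{array}{c}
\text{if $x$ is short and $\iota(x)$ lies over $\overline\Phi(E)$, or}\\
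\text{$x$ is long and $\iota^-(x)$ lies over $\overline\Phi(E)$, then }\|x\|>4\eta.
\end{array}
\end{equation}
Over $P_3$ this follows from the choice of $\eta_2$. Over $P_1\cup P_2$ we have $\overline\Phi=\mathrm{id}$. There the segments miss the entrances of long points, because $h=\kappa<d$ on $[1,2]$. They lie in $Q_{\eta/2}$, so by (\ref{cone}) the cap points they meet have height at least $c\sqrt{\eta/2}>4\eta$.

\emph{Step 3. The perturbation.} Choose a compactly supported field $V$ on $P$ whose time-one map takes $\zeta_0=(u_*,v_*)\in P_1$ to $\zeta_*$. Let $\psi$ be a compactly supported function on $P$ equal to $1$ on the support of $V$. From now on we consider only the part of $E$ over a relatively compact neighbourhood of the support of $\psi$.

Choose a coordinate $s\in[0,1]$ along the segments and a small $\ell>0$ such that $\nu\xi=\p_s$ on the two \emph{zones} $\{s\leq\ell\}$ and $\{s\geq1-\ell\}$. We take $\ell$ so small that the zones lie in $\{\rho<\vep\}$, and that $|t|>3$ wherever the zones over $P_2\cup P_3$ meet a tube. Let $f(s)$ be a smooth function which vanishes near $0$ and $1$ and equals $1$ on a neighbourhood of $[\ell,1-\ell]$.

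Write $Z_*=Z_{\nu^{\vep,\delta}}$. On $\pi^{-1}(E)$ use the coordinates $(\zeta,\vartheta,s)$, where $\vartheta$ is the value of $\theta$ at the initial point of the $Z_*$--segment. Then $Z_*$ is a positive multiple of $\p_s$, and it equals $\delta\p_s$ over the zones.

The change $\Delta(\zeta)\in\T$ of $\theta$ along a whole segment does not depend on $\delta$. Over a tube it is zero by (\ref{mirror}). Outside the tubes, the parts of the segment in $B_+$ and $B_-$ are radial and have the same length and speed, by Lemma~\ref{collapse}(ii). Their contributions cancel, since $\mu=\pm1$ on $B_\pm$.

For a parameter $\omega\in[0,1]$ let $\widehat V=V+\omega\psi\p_\vartheta$, and put
\[Y=(Z_*f)\widehat V=\delta f'(s)\widehat V,\qquad Z'=Z^{\vep,\delta}+Y.\]
The field $Y$ is invariant and is supported over the zones. There we have
\[\theta=\vartheta+s/\delta\qquad\text{and}\qquad\theta=\vartheta+\Delta(\zeta)+(1-s)/\delta,\]
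respectively. So in the fixed coordinates $(\zeta,\theta,s)$ the field $\widehat V$ equals
\[V+\omega\psi\p_\theta\qquad\text{and}\qquad V+(\omega\psi+V\Delta)\p_\theta,\]
respectively. Neither expression involves $\delta$. Therefore $Y\to0$ as $\delta\to0$, uniformly in $\omega$.

\emph{Step 4. Admissibility.} For small $\delta$ we have $Z'\in\cV$. Define
\[\Phi'(\zeta,\vartheta,s)=\big(\phi_{\widehat V}^{f(s)}(\zeta,\vartheta),s\big)\]
on $\pi^{-1}(E)$, and $\Phi'=\mathrm{id}$ elsewhere. This is an equivariant diffeomorphism, equal to the identity near $\pi^{-1}(S)$. It sends $\p_s$ to $\p_s+f'\widehat V$, so it maps the orbits of $Z_*$ onto those of $Z_*+Y$. Since $\Phi=\mathrm{id}$ on $\{\rho\leq3\vep\}$, condition (A1) holds for $Z'$ with $\Phi\circ\Phi'$. Moreover, $Z'$ and $Z^{\vep,\delta}$ have the same transit map through the box $\pi^{-1}(\overline\Phi(E))$.

Short tracks are defined by the flow itself, and they satisfy (A2) and contain no other track. A long track of $Z^{\vep,\delta}$ which misses the zones does not change. A long track which meets a zone enters $\{\rho<\vep\}$, so it is standard. In particular $|t|<3$ on it. Hence it meets the zone over $P_1$, its height lies between $\eta/2$ and $2\eta$, and it contains a whole segment of the box. As the transit map is unchanged, the corresponding $Z'$--orbit still reaches the right exit. This proves (A2). We call the resulting tracks \emph{modified}.

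It remains to check (A3) for pairs involving a modified track $\gamma(x)$. Its $Z'$--orbit crosses the box once and is unchanged outside it. So the tracks on this orbit outside the box belong to cap points, and (\ref{height}) applies to those contained in $\gamma(x)$. Any other long track on this orbit misses the zones, so it lies in the box between them. By (\ref{high}), these tracks and the short tracks met in the box have height greater than $4\eta>2\|x\|$. Thus $Z'$ is admissible.

\emph{Step 5. The marked orbit.} The track starting at $z_j$ lies over $S$, so $Y$ vanishes on it. Near $y_*$ its projection advances by $O(\delta)$ during one turn around the fibre. Hence the $X(Z')$--orbit of $z_j$ enters the collar of a cap point which tends to $\iota^{-1}(y_*,\theta_a)$ as $\delta\to0$. It then passes through $\iota^-(x_\delta)$, where $x_\delta\to x_*$ and $x_\delta$ does not depend on $\omega$.

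The track $\gamma(x_\delta)$ enters the box over a line $\zeta_\delta\to\zeta_0$. Between the zones it lies over the image under $\overline\Phi$ of the orbit $\phi_V^1(\zeta_\delta)$, which tends to $\zeta_*$. For small $\delta$ this part of its projection therefore meets $\pi(U_0)$. Changing $\omega$ rotates this part of the track by $\omega$ along the fibres. So we can choose $\omega$ such that $\gamma(x_\delta)$ contains a point $q'\in U_0$.

The point $q'$ lies in no collar and in no smaller track of $Z'$. Indeed, such a track is not modified, and in passing from $Z$ to $Z'$ the collars and the unmodified tracks have changed only in $\{\rho\leq3\vep\}$ and over $\{|v|\leq\eta_1\}$. By Lemma~\ref{follow}, the $X(Z')$--orbit of $z_j$ passes through $q'$. Finally, $X(Z')=X(Z)$ outside $\{\rho\leq3\vep\}$, so the orbit continues from $q'$ into $U$.
\end{proof}

\section{Minimal flows}\label{secmin}
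\begin{Th}\label{main}
Every closed connected manifold of dimension at least five which admits a free smooth action of the circle carries a minimal flow of class $C^\infty$. In particular, the sphere $\s^{2k+1}$ carries such a flow for every $k\geq2$.
\end{Th}

\begin{proof}
Let $\mathcal X$ be the closure of $\{X(Z):Z\text{ admissible}\}$ in the Fr\'echet space of smooth vector fields on $M$. It is a complete metric space, and it is nonempty by Remark~\ref{standard}.

For a nonempty open set $U\subset M$, let $\mathcal O(U)$ be the set of fields in $\mathcal X$ all of whose forward orbits meet $U$. If $X\in\mathcal O(U)$, then $M$ is covered by finitely many compact sets, each of which is mapped into $U$ by some $\phi_X^t$ with $t\geq0$. Hence $\mathcal O(U)$ is open in $\mathcal X$. It is dense by Proposition~\ref{steer} and the continuity of $Z\mapsto X(Z)$.

Let $(U_i)$ be a countable base of the topology of $M$, consisting of nonempty sets. By Baire's theorem, $\bigcap_i\mathcal O(U_i)$ is nonempty. Every forward orbit of a field in this intersection is dense. For the spheres, use the Hopf action.
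\end{proof}

\begin{Remark}
Theorem~\ref{main} also applies to the odd-dimensional real projective spaces of dimension at least five. It applies to $\T\times N$ for every closed connected manifold $N$ with $\dim N\geq4$, even when $N$ carries no minimal homeomorphism, as for $N=\s^4$.
\end{Remark}

\appendix
\section{Open problems}
The assumption $n\geq5$ is essential in Step~2 of the proof of Proposition~\ref{steer}, where an arc in $\cM_j$ has to avoid the curves in (\ref{thin}). In lower dimensions the orbits which meet $S$ may separate the target from the marked orbit. We do not know how to overcome this.

\begin{Problem}
Does $\s^3$ carry a minimal flow? Does $\T\times\s^3$?
\end{Problem}

The circle action provides a source and a sink near which the transverse motion is slow, and it allows us to work with invariant perturbations. It is natural to ask whether it can be dispensed with.

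\begin{Problem}
Does every closed connected manifold of dimension at least five with zero Euler characteristic carry a smooth minimal flow?
\end{Problem}

The fields used above are flat at the source and the sink, and they preserve no volume form.

\begin{Problem}
Does $\s^5$ carry a minimal flow which is real-analytic, or one which preserves a smooth volume?
\end{Problem}

\begin{thebibliography}{99}
\bibitem{An-Ka}D.V.\ Anosov, A.B.\ Katok, {\em New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{Be-Go-He}P.\ Berger, N.\ Gourmelon, M.\ Helfter, {\em Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.

\bibitem{Be}A.S.\ Besicovitch, {\em A problem on topological transformations of the plane. II}, Proc. Cambridge Philos. Soc. 47 (1951), 38--45.

\bibitem{Fa-He}A.\ Fathi, M.R.\ Herman, {\em Existence de diff\'eomorphismes minimaux}, Ast\'erisque 49 (1977), 37--59.

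\bibitem{Fi-Ho}J.W.\ Fish, H.\ Hofer, {\em Feral curves and minimal sets}, Ann. of Math. (2) 197 (2023), 533--738.

\bibitem{Fr-Le}K.\ Fr\k{a}czek, M.\ Lema\'nczyk, {\em On Hausdorff dimension of the set of closed orbits for a cylindrical transformation}, arXiv:1006.4498.

\bibitem{Gh}\'E.\ Ghys, {\em Construction de champs de vecteurs sans orbite p\'eriodique (d'apr\`es Krystyna Kuperberg)}, Ast\'erisque 227 (1995), 283--307.

\bibitem{Go}W.H.\ Gottschalk, {\em Minimal sets: an introduction to topological dynamics}, Bull. Amer. Math. Soc. 64 (1958), 336--351.

\bibitem{Ku-Ku}G.\ Kuperberg, K.\ Kuperberg, {\em Generalized counterexamples to the Seifert conjecture}, Ann. of Math. (2) 144 (1996), 239--268.

\bibitem{Ku}K.\ Kuperberg, {\em A smooth counterexample to the Seifert conjecture}, Ann. of Math. (2) 140 (1994), 723--732.

\bibitem{Sm1}S.\ Smale, {\em On gradient dynamical systems}, Ann. of Math. (2) 74 (1961), 199--206.

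\bibitem{Sm2}S.\ Smale, {\em Mathematical problems for the next century}, in Mathematics: frontiers and perspectives, 271--294, Amer. Math. Soc., Providence, RI, 2000.

\bibitem{We}K.\ Wehrheim, {\em Smooth structures on Morse trajectory spaces, featuring finite ends and associative gluing}, Geom. Topol. Monogr. 18 (2012), 369--450.

\bibitem{Wi}F.W.\ Wilson, {\em On the minimal sets of non-singular vector fields}, Ann. of Math. (2) 84 (1966), 529--536.
\end{thebibliography}
\end{document}
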